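\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\net}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\ball}{Ball}

\begin{document}

\title{Capacitated Clustering in Doubling Metrics:\\
An Efficient Scheme for $k$-Median and Hardness for $k$-Means}
\author{Claude}
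\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study clustering with uniform hard capacities in metrics of doubling dimension $d$.

For capacitated $k$-median we give a $(1+\eps)$-approximation in time $f(\eps,d)\,n^{O(1)}$ that opens at most $k$ centers and violates no capacity. Cohen-Addad [SODA 2020] gave a QPTAS in doubling metrics and a PTAS in the plane. To our knowledge, not even a polynomial-time constant-factor approximation was known in $\R^3$.

We also show that, unless $\mathrm{P}=\mathrm{NP}$, no larger power of the distance admits a PTAS: for every $p>1$, and in particular for $k$-means, the problem is APX-hard in $\R^3$. Hence the QPTAS stated in earlier work for $p>1$ cannot exist unless NP has randomized quasi-polynomial algorithms.
\end{abstract}

\section{Introduction}

In capacitated clustering we open $k$ centers and assign every client to one of them, with at most $u$ clients per center. The goal is to minimize the sum of the $p$th powers of the assignment distances. The case $p=1$ is capacitated $k$-median and the case $p=2$ is capacitated $k$-means.

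In general metrics the best known ratio for capacitated $k$-median is $O(\log k)$, by tree embeddings~\cite{ABMMW}. Constant ratios are known with $(1+\eps)k$ centers~\cite{Li17,Li16,DaiLi}, with capacities $(1+\eps)u$~\cite{DemirciLi,DaiLi}, or in time exponential in $k$~\cite{ABMMW,CL}.

Without capacities, low dimension is enough for a PTAS, by portals~\cite{ARR,KR,CFS} or by local search~\cite{CKM,FRS}. With capacities the closest work is that of Cohen-Addad~\cite{CA}. He gave a $(1+\eps)$-approximation for $k$-median in $\R^2$ in time $n^{1/\eps^{O(1)}}$, and one in doubling metrics in time $n^{(\log n/\eps)^{O(d)}}$. The latter is stated for every $p\ge1$. Recently, Cheng, Mo and Ding~\cite{CMD} obtained polynomial time in doubling metrics by opening $(1+\eps)k$ centers. Their ratio for $k$-median with hard capacities is $1+2e^{-\eps}$, up to an arbitrarily small additive constant, and their capacities may be non-uniform. With only $k$ centers, we know of no polynomial-time ratio better than $O(\log k)$, even in $\R^3$.

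\subsection{Our Results}

\begin{definition}
An instance of \emph{capacitated $k$-clustering} with exponent $p$ consists of clients $C$ and candidate centers $F$, located at points of a metric space $(X,\dist)$, and integers $u$ and $k$. Several clients or candidates may share a point. The task is to find $S\subseteq F$ with $|S|\le k$ and a map $\alpha:C\to S$ that sends at most $u$ clients to each center and minimizes $\sum_{c}\dist(c,\alpha(c))^p$. We write $n=|C|+|F|$.
\end{definition}

A metric has doubling dimension at most $d$ if every ball is covered by $2^d$ balls of half its radius. Subsets of $\R^d$, under any norm, have doubling dimension $O(d)$.

\begin{theorem}\label{thm:eptas}
There is a randomized algorithm that, given an instance of capacitated $k$-median in a metric of doubling dimension $d$, outputs a $(1+\eps)$-approximate solution with probability at least $1/2$ in time $f(\eps,d)\,n^{O(1)}$. The exponent of $n$ is an absolute constant.
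\end{theorem}

Even in the plane, this removes $\eps$ from the exponent of $n$. We make no attempt to keep $f$ small. Our second result shows that the restriction to $p=1$ is necessary.

\begin{theorem}\label{thm:hard}
There is a constant $c_0>0$ such that, for every fixed $p>1$, it is NP-hard to approximate capacitated $k$-clustering with exponent $p$ in $\R^3$ within a factor $1+c_0$, even when $u=3$.
\end{theorem}

The two theorems settle the existence of approximation schemes for all $p\ge1$ in $\R^d$, $d\ge3$, and in doubling metrics. Theorem~\ref{thm:hard} conflicts with the case $p>1$ of the QPTAS in~\cite{CA}; we return to this at the end of Section~\ref{sec:hard}. We do not settle non-uniform capacities, or the case $p>1$ in the plane.

\subsection{Techniques}

In the dynamic programs of~\cite{ARR,Talwar}, an assignment edge may pay a detour at each of $\log n$ levels. A region therefore needs $(\log n)^{\Theta(d)}$ portals, and with capacities the table must record how many clients cross each of them. This is the source of the quasi-polynomial running time.

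We use a dynamic program only to improve a current solution. A region in which no center changes is solved exactly by a flow computation and is not subdivided. As a result, fine portals are needed only where a boundary passes close to the changed centers. Call a change \emph{sparse} if these centers look at most one-dimensional at every scale. A random boundary comes close to such a set a constant number of times per scale in expectation. About $\sqrt{\log n}$ portals per region then suffice, and the table has polynomial size. A sparse change may still move arbitrarily many centers, for instance along a curve.

\paragraph{Main Result: Proposition~\ref{prop:main}.}
The difference between any two solutions can be cut, at small cost, into sparse changes that each respect $k$ and the capacities. The proof has three steps. First we pair up most centers of the two solutions, and save a few centers among the unpaired ones. Then we sample the chains along which clients are reassigned, which groups the pairs into components connected by short graphs. Finally we cut out dense balls. At small scales a cut is repaired by carrying fewer than $u$ clients from each of a few points. At large scales it is repaired with the saved centers.

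Several ingredients come from earlier work. Bootstrapping from a previous solution, rounding the portal counts, and the matching that leaves unmatched centers half empty are from~\cite{CA}. Portals adapted to the centers go back to~\cite{KR}, and isolated pairs to~\cite{CKM}. Cutting out dense balls and trying several random partitions follow the TSP scheme of~\cite{BGK}. Our sampling argument is in the spirit of~\cite{KKT}, and our last rounding step follows~\cite{Li17}.

\bigskip
The hardness result rests on one observation. When $p>1$, a finely spaced line of full centers transports clients almost for free, so an arbitrary graph can be wired in $\R^3$.

\subsection*{Organization of the Paper}
Section~\ref{sec:moves} states Proposition~\ref{prop:main} and explains how it is used, and Section~\ref{sec:struct} proves it. Section~\ref{sec:dp} gives the dynamic program and Section~\ref{sec:hard} the reduction.

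\section{Preliminaries}

Until Section~\ref{sec:hard} we take $p=1$. We assume that $\eps$ is small, $d\ge1$, $|X|\le n$, $k\le|F|$ and $u\le|C|\le ku$. Opening more centers never hurts, so a \emph{solution} is a set of exactly $k$ centers. For $S\subseteq F$, $\cost(S)$ is the cost of the best assignment to $S$, which a min-cost flow computes. We also call candidates \emph{facilities}.

We identify a set of clients or facilities with the measure on $X$ that counts its members at each point, and write $\delta_x$ for the unit mass at $x$. For a signed measure $m$ of total mass zero, $\|m\|$ is the least cost of transporting its positive part to its negative part. This is a norm. We also use K\H{o}nig's theorem: a bipartite multigraph of maximum degree at most $u$ is a union of $u$ matchings.

\subsection{Doubling Metrics and Random Partitions}

We first bound the aspect ratio. The case $\opt=0$ can be tested directly. Otherwise, guess the largest distance $D$ paid in an optimal solution, so that $D\le\opt\le nD$. Move every point to the nearest point of a maximal $(\eps D/n)$-separated subset; this changes every cost by at most $2\eps D$. Number the components of the graph that joins points at distance at most $2D$, and reset the distance between the $i$th and $j$th components to $5nD|i-j|$. The new metric has doubling dimension $O(d)$. The optimal solution stays within components, and so does every $2$-approximation. After rescaling, distinct points are at distance at least $1$, $\opt\ge1$, and the diameter is less than $2^h$, where $\log n\le h=O(\log(n/\eps))$.

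A set is \emph{$t$-separated} if its pairwise distances are at least $t$. A ball of radius $R\ge t$ contains $(2R/t)^{O(d)}$ points of such a set. For every power of two $t$, fix a maximal $t$-separated set $\net_t\subseteq X$, with $\net_{2t}\subseteq\net_t$. Thus $\net_t=X$ for $t\le1$. Balls are closed, and a ball is \emph{cut} by a partition if it meets two parts.

\begin{lemma}[\cite{GKL,Talwar}]\label{lem:partition}
For every $\Delta>0$ one can sample, in polynomial time, a partition of $X$ into parts of diameter less than $\Delta$ with the following properties. Each ball of radius $r$ is cut with probability at most $\beta r/\Delta$, where $\beta=O(d)$. Each set of diameter at most $2\Delta$ meets $2^{O(d)}$ parts.
\end{lemma}

\section{Sparse Moves}\label{sec:moves}

Fix a solution $L$ and an optimal assignment $\alpha$ to it. Let $L_c=\dist(c,\alpha(c))$, and let $\nu=\sum_c\delta_{\alpha(c)}$ be the load. A \emph{move} is a triple $(S,U,\sigma)$. Here $S\subseteq F$ is the new set of centers, $U\subseteq C$ is a set of \emph{released} clients, and $\sigma$ is an integer signed measure of mass zero with $\nu+\sigma\le uS$. Its \emph{imbalance}, \emph{value} and \emph{size} are
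\[
m=\sum_{c\in U}(\delta_c-\delta_{\alpha(c)})-\sigma,\qquad
\val=\|m\|-\sum_{c\in U}L_c,\qquad
\size=\|m\|+\sum_{c\in U}L_c .
\]

\begin{fact}\label{fact:move}
Every move satisfies $\cost(S)\le\cost(L)+\val$.
\end{fact}
\begin{proof}
We have $C-(\nu+\sigma)=\sum_{c\notin U}(\delta_c-\delta_{\alpha(c)})+m$, which has norm at most $\cost(L)+\val$. Transport $C+(\nu+\sigma)^-$ to $(\nu+\sigma)^+\le uS$ at this cost, and keep only the clients.
\end{proof}

\begin{definition}
A nonempty set $P\subseteq X$ is \emph{$q$-sparse} if, for all $0<t\le R$, every $t$-separated subset of $P$ has at most $qR/t$ points in each ball of radius $R$.
\end{definition}

A union of $j$ such sets is $jq$-sparse. The changed centers need not lie in $P$ exactly, but we pay for their distance to it. For a move $\mu=(S,U,\sigma)$, put
\[
\val(\mu,P)=\val(\mu)+u\sum_{f\in S\triangle L}\dist(f,P).
\]

\begin{proposition}\label{prop:main}
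For all $\eps$ and $d$ there is $q$ with the following property. Let $L$ and $O$ be solutions and let $H=\cost(L)+\cost(O)$. There are at most $n^2$ moves $\mu_i$, each with at most $k$ centers, and $q$-sparse sets $P_i$, such that
\[
\sum_i\size(\mu_i)=O(H)\qquad\text{and}\qquad
\sum_i\val(\mu_i,P_i)\le\cost(O)-\cost(L)+O(\eps H).
\]
The hidden constants are absolute.
\end{proposition}

\begin{lemma}\label{lem:dp}
There is a randomized algorithm that, given $L$, runs in time $f(\eps,d,q)\,n^{O(1)}$ and outputs a solution $L'$ with $\cost(L')\le\cost(L)$. For every move $\mu$ with at most $k$ centers and every $q$-sparse $P$,
\[
\E[\cost(L')]\le\cost(L)+\val(\mu,P)+\eps\size(\mu).
\]
\end{lemma}

These two statements imply Theorem~\ref{thm:eptas}. Start from any solution and apply Lemma~\ref{lem:dp} repeatedly. Take $O$ optimal, pad the list of Proposition~\ref{prop:main} with empty moves to length $n^2$, and average over it. For an absolute constant $c$ this gives
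\[
\E[\cost(L')]\le\cost(L)-\Phi(L)/n^2,\qquad\text{where }\Phi(L)=(1-c\eps)\cost(L)-(1+c\eps)\opt .
\]
So each round multiplies the upper bound on $\E[\Phi]$ by $1-(1-c\eps)/n^2$. Initially $\Phi\le n2^h$, so after $O(n^2\log(n/\eps))$ rounds the expected cost is $(1+O(\eps))\opt$. Apply Markov's inequality to $\cost(L)-\opt\ge0$ and rescale $\eps$.

\section{Structural Result}\label{sec:struct}

We describe changes to $L$ by walks in a network on $X\cup\{\bot\}$. It has four kinds of steps:
\begin{itemize}
\item a \emph{metric} step $x\to y$, of cost $\dist(x,y)$, usable any number of times;
\item a \emph{release} step $\alpha(c)\to c$, of cost $-L_c$, usable once for each client $c$;
\item a \emph{spare} step $x\to\bot$, of cost $0$, usable $uL(x)-\nu(x)$ times;
\item a \emph{free} step $\bot\to x$, of cost $0$, usable any number of times.
\end{itemize}
A \emph{route} is a walk from a \emph{tail} in $L\cup\{\bot\}$ to a \emph{head} in $(F\setminus L)\cup\{\bot\}$. It is \emph{full} if both are facilities and \emph{half} if exactly one is. Its value is the sum of the costs of its steps. Its length is the sum of their absolute costs, or the distance from tail to head if the route is full and this is larger.

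A \emph{diagram} $\D$ consists of sets $A\subseteq L$ and $B\subseteq F\setminus L$ and a family of routes from $A\cup\{\bot\}$ to $B\cup\{\bot\}$ that jointly obey the limits above. Each $a\in A$ must be the tail, and each $b\in B$ the head, of exactly $u$ routes. We write $\val(\D)$ and $\len(\D)$ for the total value and length. The \emph{count} of $\D$ is $|B|-|A|$.

A diagram defines a move. Let $S=(L\setminus A)\cup B$, let $U$ be the clients whose release step is used, and let $\sigma(x)$ be $u(B-A)(x)$ plus the number of spare steps at $x$ minus the number of free steps at $x$. Then $\nu+\sigma\le uS$, and the metric steps transport the imbalance. So the move has value at most $\val(\D)$ and size at most $\len(\D)$. The same argument with $A=B=\emptyset$, together with Fact~\ref{fact:move}, shows that a closed walk obeying the limits has nonnegative value. We discard closed walks, including routes from $\bot$ to $\bot$, whenever they appear.

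\paragraph{The initial diagram.}
Let $\alpha^*$ be an optimal assignment to $O$, with load $\nu^*$. Take the steps $\alpha(c)\to c\to\alpha^*(c)$ for all clients, all spare steps, and $uO(x)-\nu^*(x)$ free steps into each $x$. The net outflow at $x$ is $u(L-O)(x)$. Decomposing this flow into walks, broken at $\bot$, gives a diagram with $A=L\setminus O$ and $B=O\setminus L$. It has count $0$, value at most $\cost(O)-\cost(L)$ and length at most $H$.

\paragraph{Chains.}
Let $M$ be a matching between $A$ and $B$. A \emph{pair} $Q=(a,b)\in M$ has length $\ell_Q=\dist(a,b)$, and $\ell(M)=\sum_Q\ell_Q$. At each pair, \emph{link} the $u$ routes with head $b$ bijectively to the $u$ routes with tail $a$. The routes then form \emph{chains}. A chain is either closed, or starts at $\bot$ or an unmatched facility and ends at $\bot$ or an unmatched facility. If a chain passes twice through a pair, exchanging the two links splits it, so we assume that none does.

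The length of a chain is the total length of its routes and pairs. These lengths sum to $\len(\D)+u\ell(M)$. To \emph{detach} a chain from $Q=(a,b)$, concatenate its two routes at $Q$ through a metric step $b\to a$, and add a new route consisting of the step $a\to b$. The result is again a diagram, and its value and length grow by at most $2\ell_Q$.

\bigskip
From now on $\eta=\eps$ and $\xi=\eta^2/12$. The next three lemmas are the three steps of the proof.

\subsection{Pairing the Centers}

\begin{lemma}\label{lem:pair}
There are diagrams $\D_i$ on disjoint sets of facilities, with matchings $M_i$ that leave $N_i$ facilities unmatched, such that $\D_i$ has count at most $-\lfloor\xi N_i\rfloor$ and
\[
\sum_i\bigl(\len(\D_i)+u\ell(M_i)\bigr)=O(H),\qquad
\sum_i\val(\D_i)\le\cost(O)-\cost(L)+O(\eta H).
\]
\end{lemma}

\begin{proof}
\emph{A short matching.}
The full routes of the initial diagram form a bipartite multigraph, which we split into $u$ matchings. Color $u'=\lceil u/2\rceil$ of them red and the rest blue. An \emph{augmenting path} alternates blue and red routes, begins and ends with a blue one, and joins two facilities of red degree less than $u'$. While one exists, exchange the colors on it. Red degrees never decrease, so in the end every facility has at most $u'$ red and at most $u-u'$ blue full routes.

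Split the red routes into $u'$ matchings and let $M$ be the shortest. Then $u\ell(M)\le2H$, and every unmatched facility has red degree less than $u'$. Color the half routes so that every facility has exactly $u'$ red routes, and link only routes of the same color. A blue chain between two unmatched facilities would give an augmenting path. A red one ends with a full red route. Hence at most $u'-1\le u/2$ of the chains ending at an unmatched $b\in B$ start in $A$.

\smallskip
\emph{Saving centers.}
For unmatched $b\in B$, let $a(b)$ be the nearest unmatched facility of $A$, and let $\ell_b=\dist(b,a(b))$. Take a maximal family of disjoint \emph{couples} $(b,b')$ of unmatched facilities of $B$ with $\dist(b,b')\le2\ell_b/\eta$. Say there are $s$ couples.

By maximality, the balls $\ball(b,\ell_b/\eta)$ of the uncoupled $b$ are disjoint, so their facilities $a(b)$ are distinct. This accounts for all unmatched facilities except $2s$ in $A$ and $2s$ in $B$. For uncoupled $b$, call $(a(b),b)$ \emph{isolated} if its ball contains no other unmatched facility. The $4s$ exceptions spoil at most $4s$ balls. So at most $12s$ unmatched facilities lie outside isolated pairs.

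We \emph{merge} a couple $(b,b')$ as follows. Detach each chain from $\bot$ to $b$ or $b'$ from all its pairs, and delete the resulting route. Extend the other chains ending at $b$ by a metric step to $b'$. At most $u$ chains now end at $b'$. Fill $b'$ up with free steps and remove $b$ from $B$.

Every chain from $A$ to $b$ has length at least $\ell_b$. So merging raises value and length by $O(\Lambda/\eta)$, where $\Lambda$ is the total length of the chains ending at $b$ or $b'$. These quantities $\Lambda$ sum to $O(H)$. We merge the $\lfloor\eta^2s\rfloor$ couples with smallest $\Lambda$. This costs $O(\eta H)$, and the count becomes $-\lfloor\eta^2s\rfloor$.

\smallskip
\emph{Isolated pairs.}
Link the routes at the isolated pairs too. A \emph{segment} is a full route or one of $u$ copies of a pair of $M$. For an isolated pair $Q=(a,b)$, let $w_Q$ be the total length of the segments with an endpoint in its ball. The balls are disjoint, so $\sum_Qw_Q=O(H)$. If $w_Q\ge u\ell_Q$, we will add $Q$ to the matching; this adds $O(H)$ to $u\ell(M)$ in total.

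Otherwise, by averaging, there is $\rho\in[\ell_Q,\ell_Q/\eta]$ such that the number $J$ of segments with exactly one endpoint in $\ball(b,\rho)$ satisfies $J\le2\eta w_Q/\ell_Q<2\eta u$. As $J<u$, no pair of $M$ is among them. Let $T$ consist of $Q$ and the pairs of $M$ inside $\ball(b,\rho)$. It contains all facilities of the diagram in that ball. At most $J$ chains visit both $T$ and a facility outside $T$. Detach them from all pairs of $T$, at a cost of at most
\[
2J\bigl(\ell_Q+\ell(M\cap T)\bigr)\le4\eta\bigl(w_Q+u\ell(M\cap T)\bigr).
\]
Doing this for all such $Q$ simultaneously costs $O(\eta H)$. Each $T$ is now a separate diagram of count $0$. We give it the matching $M\cap T$, which leaves two facilities unmatched. The remaining diagram has count $-\lfloor\eta^2s\rfloor$ and at most $12s$ unmatched facilities.
\end{proof}

\subsection{Sampling the Chains}

A \emph{skeleton} of a diagram is a graph $G$ on the locations of its facilities. We write $\ell(G)$ for the sum of the distances spanned by its edges.

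\begin{lemma}\label{lem:sample}
Let $\D$ be a diagram, let $M$ be a matching that leaves $N$ facilities unmatched, and let $\Lambda=\len(\D)+u\ell(M)$. There are diagrams $\D_0,\D_1,\dots$ that partition the facilities of $\D$, with skeletons $G_j$, such that:
\begin{enumerate}
\item $\D_0$ has the count of $\D$ and at most $Nu$ half routes, and $G_0$ has at most $N$ components;
\item every other $\D_j$ has count $0$ and no half route, and $G_j$ is connected;
\item $\sum_j\val(\D_j)\le\val(\D)+O(\eta\Lambda)$, $\sum_j\len(\D_j)=O(\Lambda)$ and $u\sum_j\ell(G_j)=O(\Lambda/\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Link the routes into chains. Form a hypergraph whose vertices are the pairs and one vertex $*$ that stands for all unmatched facilities. Each chain is a hyperedge on the vertices it visits. Order the vertices with $*$ highest.

Sample each chain independently with probability $\theta=\min(1,1/(\eta u))$. The \emph{leader} of a component of the sample is its highest vertex. The \emph{home} of a chain is the component with the highest leader among those it meets. Detach every chain from the pairs outside its home.

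Fix a pair $Q$. For a chain $\gamma$ through $Q$, let $E_\gamma$ be the event that, in the sample with $\gamma$ removed, $Q$ is not in the home of $\gamma$. This event is independent of whether $\gamma$ is sampled, and $\gamma$ is detached from $Q$ only if it is unsampled and $E_\gamma$ holds.

If $\gamma$ is sampled and $E_\gamma$ holds, then every path in the sample from $Q$ to its leader uses $\gamma$. A shortest such path uses at most one chain through $Q$. So at most one sampled $\gamma$ satisfies $E_\gamma$, which gives $\sum_\gamma\theta\Pr[E_\gamma]\le1$. The expected number of chains detached from $Q$ is therefore at most $(1-\theta)/\theta\le\eta u$. Hence value and length grow by at most $2\eta\Lambda$ in expectation.

Let $G$ have an edge for each pair, and an edge from tail to head for each full route of a sampled chain. Then $\E[u\ell(G)]\le\Lambda/\eta$. Fix an outcome in which both quantities are at most three times these bounds. The diagram now splits along the components of the sample, and $\D_0$ is the component of $*$. Every other component is connected in $G$, and every component of $G$ within $\D_0$ contains an unmatched facility.

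Finally, consider a chain from $\bot$ to $\bot$. It still passes through a pair, so it begins with a route $\bot\to b$ and ends with a route $a\to\bot$. Concatenate these into one full route from $a$ to $b$. The value is unchanged, and the length grows by at most the length of the chain. Half routes now remain only on chains with an unmatched end, at most one on each.
\end{proof}

\subsection{Cutting Out Dense Balls}

\begin{lemma}\label{lem:peel}
There is $q=q(\xi,d)$ with the following property. Let $N\ge1$, and let $\D$ be a diagram with count at most $-\lfloor\xi N\rfloor$, at most $Nu$ half routes, and a skeleton $G$ with at most $N$ components. Let $W=\len(\D)+u\ell(G)$. There are moves $\mu_i$ with at most $k$ centers, no more numerous than the routes of $\D$, and $q$-sparse sets $P_i$, such that
\[
\sum_i\size(\mu_i)\le\len(\D)+O(\xi W),\qquad
\sum_i\val(\mu_i,P_i)\le\val(\D)+O(\xi W).
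\]
\end{lemma}

\begin{proof}
If $W=0$ we take no move. Otherwise let $r=W/(Nu)$.

\smallskip
\emph{Setup.}
An \emph{end} of a route is a tail or head other than $\bot$. Its \emph{origin} is its facility in $\D$. We give each end a \emph{position}, initially that of its origin, and leave the walks untouched for now. We may move an end, and its \emph{displacement} is the total distance it travels. We may \emph{drop} a tail, which turns it into $\bot$; a route left with no end is discarded. We may also add a \emph{dummy} half route with a head at a chosen point.

A set of routes is \emph{integral} if, at every point, its number of tails and its number of heads are multiples of $u$. Its count is then the number of heads minus the number of tails, divided by $u$. We will remove the routes in integral \emph{pieces}, and keep the remaining routes integral.

Join one vertex of each component of $G$ to $\bot$. We maintain that every position of a remaining route is a vertex of $G$, and that every vertex of $G$ is connected to $\bot$. A \emph{strand} is a remaining route, of weight $1$, or an edge of $G$, of weight $u$. The ends of an edge are its endpoints other than $\bot$. The \emph{span} of a strand is the distance between the positions of its two ends, or $r$ if it has only one end.

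Let $c$ be a small absolute constant, and let $\zeta\le c\,\xi4^{-d}$ be a power of two. Let $\Gamma=\zeta^{-O(d)}$ bound the number of points of $\net_{\zeta R}$ in a ball of radius $4R$, and let $K=\Gamma/(c\xi)$.

At a \emph{scale} $R$, a power of two, a strand is \emph{short} if its span is at most $R$ and \emph{long} otherwise. An end is \emph{settled} if its position is in $\net_{\zeta R}$. The \emph{charge} of an end is the weight of its strand times
\[
\text{the span, if the strand is short;}\qquad R\text{, if it is long and the end is unsettled;}\qquad 0\text{ otherwise.}
\]
Let $w(x,R)$ be the total charge of the ends in $\ball(x,R)$, and let $\lambda_R=u\min(R,r)$. The ball is \emph{heavy} if $w(x,R)\ge K\lambda_R$. No ball with $R<\min(1,r)$ is heavy.

\smallskip
\emph{The process.}
We repeatedly apply the first applicable rule.
\begin{enumerate}
\item If a point carries $u$ tails of half routes, or $u$ heads of half routes, remove these $u$ routes as a piece.
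\item If some ball is heavy, take the smallest such $R$ and a point $x$ maximizing $w=w(x,R)$, and \emph{cut} as described below.
\item Make the remaining routes the last piece, and stop.
\end{enumerate}

To cut, we pick $\rho\in[2R,3R]$. A strand is \emph{inner} if it is short and all its ends lie in $\ball(x,\rho)$. The other strands with an end in this ball are \emph{crossing}. Let $J$ be the total weight of the unsettled ends of crossing strands in the ball. A short strand is crossing for at most a $\mathrm{span}/R$ fraction of the radii $\rho$, and $\ball(x,3R)$ is covered by $4^d$ balls of radius $R$. So we can choose $\rho$ with $RJ\le4^dw$.

If $R<r$, all inner routes are full. In this case we relabel fewer than $u$ of them as crossing, so that the number of inner routes is a multiple of $u$. This adds at most $2u$ to $J$.

The \emph{hubs} are the points of $\net_{\zeta R}$ in $\ball(x,4R)$. Assign each point of $\ball(x,\rho)$ to its nearest hub; the points assigned to a hub form its \emph{cell}. The \emph{rank} of a point is the largest $t$, possibly infinite, for which it lies in $\net_t$. We now perform three steps.
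\begin{enumerate}
\item[(a)] Move each end of a crossing strand that lies in $\ball(x,\rho)$ to its hub. Delete the inner edges of $G$. The inner routes form the new piece.

\item[(b)] At a point that is not a hub, the number of tails of the piece falls short of a multiple of $u$ by at most the number of tails that left in (a). In each cell, order the non-hub points at which this number is not a multiple of $u$. While there are two such points, move a tail of the piece from the last to the first. Every move fills one unit of an initial shortfall. Do the same for heads.

Steps (a) and (b) cause displacement $O(\zeta RJ)$. Afterwards the piece fails to be integral at no more than $2\Gamma$ points for tails and $2\Gamma$ for heads. The remaining routes fail only at hubs. At each such point, call the residue modulo $u$ of the tails, or of the heads, the \emph{surplus}.

\item[(c)] If $R<r$, the total numbers of tails and of heads are multiples of $u$, both in the piece and in the remainder. Move the surplus ends of the piece to one of its positions. Move those of the remainder to a hub $x^*$ of highest rank, and join all hubs to $x^*$ in $G$.

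If $R\ge r$, drop the surplus tails and complete the surplus heads with dummies, both in the piece and in the remainder. Join all hubs to $\bot$ in $G$.
\end{enumerate}
Both sets of routes are integral again. The invariant on $G$ is preserved, since a path to $\bot$ that used deleted edges can be rerouted through the hubs.

\smallskip
\emph{The cost of the process.}
Consider the potential
\[
\Psi=\sum_{\text{ends of strands}}\mathrm{weight}\cdot\bigl(2\,\mathrm{span}-\min(\mathrm{span},\ \mathrm{rank}/\zeta)\bigr)\ \ge0 ,
\]
where the rank is that of the end's position. Initially $\Psi=O(W+Nur)=O(W)$, and Rule~1 does not increase it.

In a cut, consider an end in $\ball(x,R)$ with positive charge, not on a relabelled route. If its strand is short, the strand is inner and disappears. If it is long, the rank of the end rises from at most $\zeta R/2$ to at least $\zeta R$. Either way $\Psi$ falls by at least half the charge. The relabelled routes have total charge $O(\lambda_R)$.

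No end of a strand ever moves to a point of lower rank. So moving it by a distance $y$ raises $\Psi$ by at most $4y$ times its weight. Step (c) adds $O(\Gamma\lambda_R)$ to $\Psi$ and to the displacement. In all, $\Psi$ falls by at least $w/2-O(\zeta4^dw+\Gamma\lambda_R)\ge w/4$, and the displacement is $O(\zeta4^dw+\Gamma\lambda_R)\le\xi w$.

It follows that the process terminates with total displacement $O(\xi W)$. There are $O(W/(Kur))=O(N/K)$ cuts with $R\ge r$. Each raises the total count by $O(\Gamma)$, and nothing else changes it. The total increase is an integer that is at most $\xi N$, so the counts of the pieces sum to at most $0$.

\begin{claim}
There is $T=T(\xi,d)$ such that every piece has at most $Tu$ half routes and a $T$-sparse set of positions.
\end{claim}
\begin{proof}
This is clear for Rule~1. Consider a piece cut at scale $R$ around $x$. (For the last piece, take any $x$ and any scale $R$ larger than $r$ and the diameter.) Just before the cut, no ball of radius $R'<R$ was heavy. The positions of the piece are among the positions in $\ball(x,3R)$ at that moment.

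If $R<r$, the piece has no half route. Otherwise look at scale $R'=R/2$. An end of a half route has charge $\min(r,R')$ or is settled. So a ball of radius $R'$ has fewer than $Ku$ such ends of the first kind. The settled ones lie at no more than $\Gamma$ points, with fewer than $2u$ at each, because Rule~1 did not apply. Step (c) adds $O(\Gamma u)$ half routes. This proves the first assertion.

Next, let $t\le R'<R$ with $R'$ a scale, and take a $t$-separated set of positions in $\ball(y,R'/2)$. From each of its points $z$, follow a path of $G$ to $\bot$ until it leaves $\ball(z,t/3)$. These balls are disjoint and lie in $\ball(y,R')$. At most $\Gamma$ of them contain a point of $\net_{\zeta R'}$. In each of the others, the ends on the path have total charge at least $u\min(t/3,r)$. So the set has at most
\[
\Gamma+\frac{K\min(R',r)}{\min(t/3,r)}\le\Gamma+\frac{3KR'}{t}
\]
points. Since the piece lies in $\ball(x,3R)$, covering by $2^{O(d)}$ smaller balls extends this bound to all radii and all $t$.
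\end{proof}

\emph{Grouping.}
By the claim, all counts lie in $[-T,T]$. Add imaginary pieces of count $1$ until the counts sum to zero. Order the pieces so that the partial sums stay in $[-T,T]$, by always taking next a piece whose count opposes the current sum. Two of the first $2T+2$ partial sums coincide. Make the pieces between them a group, and repeat. When at most $2T+1$ pieces remain, they form the last group. Ignoring the imaginary pieces, each group has count at most $0$, at most $T'u$ half routes, and a $T'$-sparse set $P$ of positions, where $T'=(2T+1)T$. We discard groups that contain only dummies.

\smallskip
\emph{From a group to a move.}
Let $\Delta$ be the total displacement of the ends in a group. Divide its tails into \emph{bags} of $u$ tails with a common position, and likewise its heads.

Join each tail bag to the origins of its tails. In this multigraph, bags have degree $u$ and origins have degree at most $u$. By K\H{o}nig's theorem, the bags can be matched to a set $A'$ of distinct origins at total distance at most $\Delta/u$. Prefix each route with a metric step from the facility matched to its bag, or with a free step if its tail was dropped. These steps cost at most $2\Delta$, and $u\sum_{a\in A'}\dist(a,P)\le\Delta$.

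Now delete the dummies. Consider the transportation problem that sends the heads of each bag, from their position, to $B$, with at most $u$ per facility. Sending each head to its origin costs at most $\Delta$. Take an optimal vertex of this problem. It is integral, and its support is a forest in which each tree has at most one facility that is not full. Indeed, a cycle, or a path between two such facilities, would allow a perturbation in both directions. A tree with $i$ bags and $j$ facilities thus carries more than $(j-1)u$ and at most $iu$ heads, so $j\le i$. Hence the set $B'$ of facilities used is no larger than the number of head bags, and $|B'|\le|A'|$.

Extend each route by a metric step to its facility in $B'$, at total cost at most $2\Delta$, and fill $B'$ up with free steps. The result is a diagram of count at most $0$. The number of steps used for filling is at most the number of dummies, which is at most $T'u$. So at most $2T'$ facilities of $B'$ receive fewer than $u/2$ heads, and we add their locations to $P$. The others satisfy $u\sum_b\dist(b,P)\le2\Delta$.

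We obtain a move $\mu$ with at most $k$ centers and a $3T'$-sparse set $P$. The quantities $\val(\mu,P)$ and $\size(\mu)$ exceed the total value and length of the original routes of the group by $O(\Delta)$ at most. Summing over the groups proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Apply Lemma~\ref{lem:pair}, and then Lemma~\ref{lem:sample} to each diagram. Apply Lemma~\ref{lem:peel} to each nonempty result, with $N=N_i$ for the diagram $\D_0$ coming from $\D_i$, and with $N=1$ for the others. The quantities $W$ sum to $O(H/\eta)$, so the terms $\xi W$ sum to $O(\eta H)$. The lengths sum to $O(H)$. There are at most $u|F|\le n^2$ routes, and hence at most $n^2$ moves.
\end{proof}

\section{An Efficient Scheme for Doubling Metrics -- Proof of Theorem~\ref{thm:eptas}}\label{sec:dp}

It remains to prove Lemma~\ref{lem:dp}. Let $\theta$ be a power of two that is a small constant multiple of $\eps/\beta$. Increase $h$ if necessary so that $h\ge\theta^{-2}$, and put
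\[
g=\lceil3\log_2h\rceil,\qquad s_0=12\beta q(g+1)\sqrt h,\qquad s=\theta^{-O(d)}+(g+1)s_0 .
\]

\paragraph{Regions.}
For each level $0\le j<h$, sample four independent partitions from Lemma~\ref{lem:partition} with $\Delta=2^j$. The only region of level $h$ is $X$. A region of level $j+1$ is \emph{split} by intersecting it with the parts of one of the four level-$j$ partitions. The nonempty intersections are its \emph{children}, which are regions of level $j$. There are $O(n4^h)$ regions in all. A region $Y$ of level $j$ has diameter less than $2^j$, and we fix a point $y_Y$ in it.

A region $Y$ of level $j$ \emph{holds} the clients $c\in Y$ with $L_c\le2^j$. A \emph{partial move} in $Y$ consists of a set $S_Y$ of facilities in $Y$, a set $U_Y$ of held clients, and an integer measure $\sigma_Y$ on $Y$ with $\nu+\sigma_Y\le uS_Y$ on $Y$. Its imbalance $m_Y$ is defined as before but may have nonzero mass. Its value \emph{relative to} a measure $\pi$ of the same mass is $\|m_Y-\pi\|-\sum_{c\in U_Y}L_c$.

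\paragraph{The table.}
An entry is indexed by a region $Y$ of level $j$, an integer $\kappa\le k$, and a measure $\pi=z\delta_{y_Y}+\pi^\circ$. Here $z$ is an integer. The measure $\pi^\circ$ is supported on at most $s$ points of $\net_{2^{j-g}}\cap\ball(y_Y,2^{j+2})$, and its masses are integers with at most $g$ significant binary digits. All these integers are $O(n^2)$ in absolute value. There are $2^{O(dgs)}$ choices of $\pi^\circ$.

The entry stores a partial move with $\kappa$ centers, and an upper bound $V$ on its value relative to $\pi$. It is the best of the following options, or $\infty$ if there is none.
\begin{itemize}
\item \emph{Leaf.} Order the facilities of $Y$ with those of $L$ first, and let $S_Y$ be the first $\kappa$ of them. Optimize $U_Y$ and $\sigma_Y$ by min-cost flow.
\item \emph{Split.} Choose one of the four splits and an entry $(Y_i,\kappa_i,\pi_i)$ for each child, with $\sum_i\kappa_i=\kappa$ and masses summing to that of $\pi$. Take the union of their partial moves. Release a set $U$ of clients that are held by $Y$ but by no child. By the triangle inequality, the relative value is at most
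\[
\sum_i\bigl(V_i+2^j|z_i|\bigr)+\Bigl\|\sum_i\bigl(\pi_i^\circ+z_i\delta_{y_Y}\bigr)+\sum_{c\in U}(\delta_c-\delta_{\alpha(c)})-\pi\Bigr\|-\sum_{c\in U}L_c .
\]
\end{itemize}
For a split, we enumerate the measures $\pi_i^\circ$ of the $2^{O(d)}$ children. The second term then depends on the $z_i$ only through their sum, which the masses determine. So we find the best $U$ by min-cost flow, and the best $(\kappa_i,z_i)$ by a knapsack computation. The total time is $n^{O(1)}4^h2^{2^{O(d)}gs}$. Since $gs=O_{\eps,d,q}(\sqrt h\log^3h)$, this is $f(\eps,d,q)\,n^{O(1)}$.

We output the centers of the best entry of $X$ with $\pi=0$, padded to size $k$. By Fact~\ref{fact:move}, their cost is at most $\cost(L)+V$. The leaf option with $\kappa=k$ shows that $V\le0$.

\paragraph{Hops.}
Fix a move $\mu=(S,U,\sigma)$ with $|S|\le k$ and a $q$-sparse set $P$. Write the imbalance as a sum of signed \emph{units}. Each $c\in U$ gives the units $\delta_c$ and $-\delta_{\alpha(c)}$; they are \emph{anchored} at $c$ and held by the regions that hold $c$. Each point $x$ gives $|\sigma(x)|$ units; they are anchored at $x$ and held by the regions that contain $x$. There are $O(n^2)$ units, because $\sigma\le uS$ and $\sigma$ has mass zero.

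An optimal transport pairs the units into \emph{hops}. For a hop $e$, let $\ell_e$ be the distance between its units, plus $L_c$ for each unit that comes from a client $c$. Then $\sum_e\ell_e\le2\size(\mu)$. Both units and both anchors lie in $\ball(x_e,\ell_e)$, where $x_e$ is one of the anchors. Put $t_e=\max(\ell_e,\dist(x_e,P))$.

\paragraph{A tree of regions.}
For each power of two $t$, fix a maximal $t$-separated subset $P_t$ of $P$. Let $Y$ be a region of level $i+1$. A \emph{mark} of a level-$i$ partition for $Y$ is a pair $(v,t)$ such that
\[
2^{i-g}\le t\le2^i,\qquad v\in P_t\cap\ball(y_Y,2^{i+2}),\qquad\ball(v,3t)\text{ is cut}.
\]
By sparsity, the expected number of marks is at most $\sum_t(q2^{i+2}/t)(3\beta t/2^i)=s_0/\sqrt h$. Call the partition \emph{good} for $Y$ if it has at most $s_0$ marks. It is bad with probability at most $h^{-1/2}$.

We build a tree from the root $X$ down. A region of level $j$ is a leaf if $j=0$ or if its distance to $P$ exceeds $2^j$. Any other region is split by its first good partition. If none of the four is good, we use the first one and say that the split \emph{fails}.

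Consider a non-root region $Y$ of level $j$ in the tree. Take the splits that created $Y$ and its $g$ nearest ancestors, omitting those that failed, and move the points $v$ of their marks to the nearest points of $\net_{2^{j-g}}$. Add the points of $\net_{\theta^22^j}$. Those of all these points that lie in $\ball(y_Y,2^{j+2})$ are the \emph{portals} of $Y$. There are at most $s$ of them. Units held by $Y$ lie in $\ball(y_Y,2^{j+1})$, so the restriction to the ball discards no point within $2^j$ of such a unit. In particular each of them is within $\theta^22^j$ of a portal.

A unit held by $Y$ is \emph{exposed} if its partner is not held by $Y$. Let $\pi_Y^*$ be the sum of the exposed units. Move each of them to its nearest portal, round the mass at each portal toward zero to $g$ significant digits, and put the difference into $z_Y$. This defines an index $\pi_Y$ with
\[
\|\pi_Y-\pi_Y^*\|+2^j|z_Y|=O(\err_Y),\qquad
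\err_Y=\sum_{\text{exposed units}}\bigl(\text{distance to the nearest portal}+2^{j-g}\bigr).
\]

Follow the tree in the table, with $\kappa=|S\cap Y|$ and $\pi_Y$ at each region $Y$. If the measures $\pi_Y^*$ were used, each hop would be paid exactly once, in the smallest region that holds both its units. Using $\pi_Y$ instead costs $O(\err_Y)$ at $Y$ and at its parent.

At a leaf $Y$, the table replaces $S\cap Y$ by the canonical set of the same size. This takes at most $|(S\triangle L)\cap Y|$ exchanges, because the canonical set is as close to $L\cap Y$ as its size allows. Each exchange shifts $u$ units of $\sigma$ by at most the diameter of $Y$, which is at most $\dist(f,P)$ for every $f\in Y$. Altogether,
\begin{equation}\label{eq:root}
V\le\val(\mu,P)+O\Bigl(\sum_Y\err_Y\Bigr).
\end{equation}

\paragraph{The expected error.}
Fix a unit of a hop $e$. If $\ell_e=0$ it is never exposed. If $2^j\ge\ell_e$, it is exposed at level $j$ only if a split by a partition of some level $i\ge j$ separates the anchors. For a given $i$ this has probability at most $4\beta\ell_e/2^i$, so in total at most $8\beta\ell_e/2^j$. Hence the terms $2^{j-g}$ contribute $O(\beta h2^{-g}\ell_e)$ in expectation. We bound the distances to the portals in three cases.

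\smallskip
\emph{Levels with $2^j\le t_e/\theta$.}
The distance is at most $\theta^22^j$. The levels with $2^j<\ell_e$ contribute at most $2\theta^2\ell_e$ together. Each other level contributes at most $8\beta\theta^2\ell_e$ in expectation. At such a level, the parent of the region is within $2^{j+1}$ of $P$, so $t_e\le5\cdot2^j$. There are thus $O(\log(1/\theta))$ such levels, and the total is $O(\beta\theta\ell_e)$.

\smallskip
\emph{Levels with $2^j>t_e/\theta$, when the separating split did not fail.}
Let $i\ge j$ be the level of its partition, and let $t$ be the least power of two that is at least $\max(t_e,2^{i-g})$. Then $t\le2^i$, and some $v\in P_t$ is within $2t$ of $x_e$. The ball $\ball(v,3t)$ contains both anchors, so $(v,t)$ is a mark. If $i\le j+g$, the unit is within $3t+2^{j-g}$ of a portal. If $i>j+g$, then $t>2^j$ and the same bound is immediate. Summing over $j\le i$ and then over $i$, the expected contribution is at most
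\[
\sum_{i:\,2^i>t_e/\theta}\frac{4\beta\ell_e}{2^i}\cdot O\Bigl(t_e\Bigl(1+\log\frac{\theta2^i}{t_e}\Bigr)+h2^{i-g}\Bigr)=O\bigl(\beta(\theta+h^22^{-g})\ell_e\bigr).
\]

\emph{Levels with $2^j>t_e/\theta$, when the separating split failed.}
Condition on the partitions above level $i$, which determine the region being split. The first level-$i$ partition must cut $\ball(x_e,\ell_e)$, and the other three must be bad. By independence this has probability at most $h^{-3/2}\beta\ell_e/2^i$. The distances then sum to at most $2^i$ over all $j\le i$. Summing over $i$ gives at most $\beta\ell_e/\sqrt h$.

\smallskip
Since $h\ge\theta^{-2}$ and $2^g\ge h^3$, each unit contributes $O(\beta\theta\ell_e)$ in expectation. By~\eqref{eq:root} and the choice of $\theta$, we get $\E[V]\le\val(\mu,P)+\eps\size(\mu)$. This proves Lemma~\ref{lem:dp}, and with it Theorem~\ref{thm:eptas}.\qed

\section{Hardness in $\R^3$ -- Proof of Theorem~\ref{thm:hard}}\label{sec:hard}

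We reduce from three-dimensional matching, using the following result of Petrank~\cite{Petrank}. There is a constant $c_1>0$ such that, given a family of triples on $3t$ elements, it is NP-hard to distinguish whether there are $t$ disjoint triples or at most $(1-c_1)t$. We may assume that $t$ is large and that every element lies in a triple.

\paragraph{Wires.}
Number the edges of the element--triple incidence graph $1,2,\dots$. Give each edge one integer \emph{port} at each of its two vertices, so that all ports are distinct and the ports of each vertex are consecutive. Draw a vertex as the segment of the first axis that spans its ports. Draw edge $i$, with ports $x$ and $x'$, as the polygonal path
\[
(x,0,0),\ (x,0,i),\ (x,1,i),\ (x',1,i),\ (x',0,i),\ (x',0,0).
\]
These grid paths are disjoint, and meet the vertex segments only at their own ports. Scale the drawing by $3$, and delete the open middle third of the second segment of each path. What remains is one tree for each element and each triple, which we call its \emph{wire}. The wires of an element and a triple that contains it are at distance $1$, attained across the deleted \emph{gap}. Any other two wires are at distance at least $3$.

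Let $\Lambda$ be the total length of the wires, and let $M$ be an integer with $M^{p-1}\ge6\Lambda$. For fixed $p>1$ we can take $M$ polynomial in the input size. Place \emph{sites} along the wires at spacing $1/M$. Their number $\Sigma$ is at most $2M\Lambda$. Each site gets three clients and one candidate. In addition, one site of each element wire gets an extra client, and one site of each triple wire gets an extra candidate. Set $u=3$ and $k=\Sigma+t$. There are exactly $3k$ clients.

\paragraph{Completeness.}
Suppose there are $t$ disjoint triples. Open one candidate at every site, and the extra candidates of these triples. For each chosen triple, its wire, the wires of its three elements and the three gaps between them form a tree. Send one unit of flow along this tree from each of the three extra clients to the extra center. Realize the flow by assigning, at each site, as many of its own clients to the next site as the flow prescribes. This is at most three clients, and all capacities are respected. Each of the $3t$ gaps used costs $1$, and each site costs at most $3M^{-p}$ more. The total is at most $3t+3\Sigma M^{-p}\le3t+1$.

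\paragraph{Soundness.}
Suppose there are at most $(1-c_1)t$ disjoint triples, and take any feasible solution. It opens exactly $k$ centers, and all of them are full. Since $k=\Sigma+t$, at least $t$ triple wires have all their candidates open. Each of these serves at least three clients from other wires.

An element wire has more clients than capacity, so one of its clients is served on another wire. Designate one such client for each element. Call a client \emph{bad} if it is served on another wire, unless it is designated and served by a triple that contains its element. If there are $b$ bad clients, the cost is at least $3t+b$.

A fully open triple wire that serves no bad client serves the designated clients of all three of its elements. Such triples are disjoint, so $t-b\le(1-c_1)t$. The cost is therefore at least $(3+c_1)t$, and the theorem follows with $c_0=c_1/4$.\qed

\paragraph{Remark on the QPTAS of~\cite{CA}.}
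By Theorem~\ref{thm:hard}, a QPTAS in doubling metrics for any $p>1$ would give randomized quasi-polynomial algorithms for NP. The wires suggest which step of~\cite{CA} does not extend to $p>1$. Its structural proposition forces a random, possibly correlated, set of centers to keep their clients. If this set contains a stretch of wire, any flow along the wire must jump over the stretch. For $p=1$ the jump costs the same as the short steps it replaces, but for $p>1$ it costs far more. Theorem~\ref{thm:hard} does not affect the results of~\cite{CA} for $p=1$.

\end{document}
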